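\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{cor*}{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Ind{\operatorname{Ind}}
\def\Spec{\operatorname{Spec}}
\def\Lie{\operatorname{Lie}}
\def\htt{\operatorname{ht}}
\def\red{\mathrm{red}}
\def\Z{\mathbb{Z}}
\def\g{\mathfrak{g}}
\def\HH{\mathbf{H}}
\def\DD{\mathcal{D}}
\def\NN{\mathcal{N}}
\def\OO{\mathcal{O}}
\def\VV{\mathcal{V}}
\def\De{\Delta}
\def\Na{\nabla}
\def\sub{\subseteq}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\pr}[2]{(#1,#2^{\vee})}

\begin{document}

\title{Frobenius kernel cohomology in bad characteristic}
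\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_1$ be the first Frobenius kernel of a simple, simply connected algebraic group. We prove that the cohomology ring of $G_1$ is a commutative normal domain in every characteristic, bad primes included. It is the ring of functions on a finite, purely inseparable cover of the dense orbit in the restricted nullcone. We also prove parity vanishing for $G_1$-extensions from Weyl modules to induced modules, for all primes and all weights. The proofs use tensor products with Frobenius twists and restriction to nilpotent elements. As an application, we determine the cover for special linear and symplectic groups, including the symplectic groups in characteristic two.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $\Bbbk$ of characteristic $p>0$, with Lie algebra $\g$ and first Frobenius kernel $G_1$. When $p$ exceeds the Coxeter number, $H^*(G_1,\Bbbk)$ is the coordinate ring of the nilpotent cone (\cite{AJ}, \cite{FP}). Describing this ring for smaller primes is a problem that dates from those papers; see the introduction of \cite{BNPP}. For all $p$, its spectrum is homeomorphic to the restricted nullcone
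\[
\NN_p=\{x\in\g: x^{[p]}=0\}
\]
by \cite{SFB2}, and $\NN_p$ has a dense orbit $\OO$ (\cite{NPV}, \cite{UGA}). These results give no information on nilpotent classes, and in particular none on odd cohomology when $p>2$.

Bendel, Nakano, Parshall and Pillen \cite{BNPP} solved the analogous problem for small quantum groups at most roots of unity. For good primes they reduced the modular problem to vanishing statements on $T^*(G/P)$, which are known for $GL_n$ (\cite{MvdK}, \cite{Ta}) and in some other cases. Their method requires the coroots of height divisible by $p$ to form a Levi subsystem. At bad primes this often fails: for $E_8$ and $p=2$ they form a system of type $D_8$. For bad primes, the computations we know of are confined to small rank or low degree (\cite{AJ}, \cite{BNP}, \cite{Wr}).

This paper is aimed at the bad primes. We place no restriction on $p$, and we use no parabolic resolution of $\NN_p$.

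\subsection{Two OTI functors}\label{intro oti}
Hone, Klein, Pauwels, Sherman, Yacobi and Zhang \cite{HKPSYZ} study \emph{One Tree Island (OTI) functors}. One starts from an action of $\Bbbk[t]/(t^p)$ and semisimplifies it, which discards the free part. Two such functors appear below.

\begin{enumerate}
\item For a $G$-module $V$, the cyclic group of order $p$ acts on the $p$th power of the functor $-\otimes V$. Semisimplifying gives $M\mapsto M\otimes V^{(1)}$, where $V^{(1)}$ is the Frobenius twist. For $GL(V)$ this is the OTI functor of the categorical Heisenberg action \cite[\S5.5]{HKPSYZ}.
\item For $0\neq x\in\NN_p$, restricting to $\Bbbk[x]/(x^p)$ and semisimplifying gives a functor $\Phi_x$ to the Verlinde category, as in \cite[\S4.3]{HKPSYZ}. For regular $x$ it was introduced in \cite{BFRSW}.
\end{enumerate}

We control the first functor through its values on costandard objects (compare \cite[\S8]{HKPSYZ}). For well chosen $V$, we show that it preserves a parity condition. Its iterates see all of $G_1$-cohomology. The second functor then turns cohomology classes into functions on $\NN_p$.

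\subsection{The cohomology ring}
Write $\HH=H^*(G_1,\Bbbk)$, with $G$ acting through $G\cong G/G_1$. Fix $x_0\in\OO$ and let $Z$ be its scheme-theoretic centralizer. In bad characteristic $Z$ need not be smooth.

\begin{thmA}\label{thm A}
Let $p$ be any prime.
\begin{enumerate}
\item The ring $\HH$ is a commutative normal domain.
\item The functors $\Phi_x$ define an injective ring homomorphism $\theta:\HH\to\Bbbk[\NN_p]$.
\item There is a subgroup scheme $Z_{\red}\sub Z'\sub Z$ such that $\HH\cong\Bbbk[G/Z']$ as $G$-algebras. The cover $G/Z'\to\OO$ is purely inseparable, of degree dividing $p^{\dim\Lie Z-\dim Z}$.
\end{enumerate}
\end{thmA}

\begin{cor*}
\begin{enumerate}
\item The odd cohomology of $G_1$ vanishes if $p>2$. In types $E_6$, $E_8$, $F_4$ and $G_2$ it vanishes for $p=2$ as well.
\item Let $p>2$, and $p>3$ in type $G_2$. Then $\dim H^i(G_1,\Bbbk)=\dim H^i(u_\zeta,\mathbb{C})$ for all $i$, where $u_\zeta$ is the small quantum group at a primitive $p$th root of unity.
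\end{enumerate}
\end{cor*}

\subsection{Parity vanishing}
Let $\De(\lambda)$ and $\Na(\lambda)$ be the Weyl module and the induced module of highest weight $\lambda$. We deduce Theorem~\ref{thm A} from the following result. Theorem~\ref{thm parity} says which parity occurs in (1).

\begin{thmA}\label{thm B}
Let $p$ be any prime and let $\lambda,\mu$ be any dominant weights.
\begin{enumerate}
\item Decompose $\Ext^*_{G_1}(\De(\lambda),\Na(\mu))$ according to the characters of the scheme-theoretic centre of $G/G_1$. Each component is concentrated in degrees of a single parity.
\item The $\HH$-module $H^*(G_1,\Na(\mu))$ is torsion-free.
\end{enumerate}
\end{thmA}

\subsection{Identifying the cover}
If $Z$ is smooth, as it is for very good $p$, then $Z'=Z$. In types $A$ and $C$ we can also find $Z'$ when $Z$ is not smooth.

\begin{thmA}\label{thm C}
Let $G$ be $SL_n$ or $Sp_{2n}$, and let $p$ be any prime. Then $\HH\cong\Bbbk[G/Z_{\red}]$.
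\end{thmA}

We expect that $Z'=Z_{\red}$ always holds, but we do not prove this. For spin groups and exceptional groups at bad primes, we determine $Z'$ only within the bounds of Theorem~\ref{thm A}(3).

\subsection{Motivation from parity sheaves}
Under the Finkelberg--Mirkovi\'c picture, tensoring with $V^{(1)}$ corresponds to convolution on an affine Grassmannian, and \cite{BFRSW} compares $\Phi_x$ with hypercohomology. We do not use this picture, which concerns large primes, but it suggested our argument. The reduction to minuscule and quasi-minuscule weights follows Ng\^o--Polo \cite{NP} and Juteau--Mautner--Williamson \cite{JMW}. Killing connecting maps by parity is familiar from Ginzburg \cite{Gi} and Cline--Parshall--Scott \cite{CPS}. In type $A$, the degrees in Lemma~\ref{lemma one weight} are the spins in the ribbon Pieri rule of Lascoux--Leclerc--Thibon \cite{LLT}.

Bad primes cause no trouble for the following reason. The only linear algebra we need concerns the action of a regular nilpotent element up to height $p$. The failure of surjectivity at bad primes, studied by Springer \cite{Sp}, occurs only above that height.

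\subsection{Roadmap}
Section~\ref{sec prelim} collects facts on induction and tensor powers. In Section~\ref{sec parity} we state how the first OTI functor acts on costandard modules, and deduce parity vanishing. Section~\ref{sec ring} contains the proofs of Theorems~\ref{thm A}, \ref{thm B} and \ref{thm C}. Types $E_8$, $F_4$ and $G_2$ need an additional computation, which is postponed to Section~\ref{sec qm}.

\section{Preliminaries}\label{sec prelim}

\subsection{Notation}
We follow \cite{Ja}. Fix a maximal torus $T$ and the Borel subgroup $B=TU$ of the negative roots. Write $R\supset R^+$ for the roots and positive roots, $X\supset Q$ for the weight and root lattices, $W$ for the Weyl group and $\rho$ for the half-sum of $R^+$. The \emph{class} of a weight is its image in $X/Q$. Every $G$-module is the direct sum of submodules whose weights have a single class.

Let $D^b(G)$ be the derived category of complexes of rational $G$-modules with finite-dimensional total cohomology. For $Y\in D^b(G)$, let $\HH^i(Y)$ be $H^i(G_1,Y)$, regarded as a $G$-module through $G\cong G/G_1$. Thus $\HH(Y\otimes E^{(1)})=\HH(Y)\otimes E$. The ring $\HH=\HH(\Bbbk)$ is graded commutative. There is a natural $G$-map $\g^*\to\HH^2$, and each $\HH(Y)$ is finite over $S(\g^*)$ \cite{FS}.

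\subsection{Induction}
For $y\in X$, write $\wt{y}$ for the one-dimensional $B$-module of weight $y-\rho$. Set $I=R\Ind_B^G$. By Kempf's theorem, $I\wt{\lambda+\rho}=\Na(\lambda)$ for dominant $\lambda$.

For a simple root $\alpha$, let $P_\alpha$ be the minimal parabolic and set $I_\alpha=R\Ind_B^{P_\alpha}$. We recall \cite[II.5.2--5.4]{Ja}. Let $m=\pr{y}{\alpha}$. If $m=0$ then $I_\alpha\wt{y}=0$. If $m>0$ then
\[
I_\alpha\wt{y}=\Na_\alpha\wt{y},\qquad I_\alpha\wt{s_\alpha y}=\De_\alpha\wt{y}[-1],
\]
where $\Na_\alpha\wt{y}$ and $\De_\alpha\wt{y}$ are the $m$-dimensional induced and Weyl modules of the Levi factor. They are simple when $m\leq p$, so
\begin{equation}\label{eq bott step}
I_\alpha\wt{s_\alpha y}\cong I_\alpha\wt{y}[-1]\qquad\text{if }0<\pr{y}{\alpha}\leq p.
\end{equation}

\begin{lemma}\label{lemma bott}
Suppose that $\pr{y}{\beta}\geq -p$ for all $\beta\in R^+$. If $y$ is singular for $W$, then $I\wt{y}=0$. Otherwise $I\wt{y}\cong\Na(wy-\rho)[-\ell(w)]$, where $wy$ is dominant.
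\end{lemma}

\begin{proof}
Consider the multiset of negative values of $y$ on positive coroots. If $\alpha$ is simple and $\pr{y}{\alpha}<0$, then passing to $s_\alpha y$ deletes this value and keeps the others. Apply \eqref{eq bott step} until $y$ is dominant. A dominant singular weight vanishes on a simple coroot.
\end{proof}

\subsection{Costandard filtrations of complexes}
Recall that $\Hom(\De(\lambda),\Na(\mu)[i])$ is $\Bbbk$ if $\lambda=\mu$ and $i=0$, and is zero otherwise \cite[II.4.13]{Ja}.

\begin{lemma}\label{lemma filtration}
Every $Y\in D^b(G)$ is an iterated extension of objects $\Na(\lambda)[-i]$ for which $\Hom(\De(\lambda),Y[i])\neq0$.
\end{lemma}

\begin{proof}
Choose a finite saturated set of dominant weights containing the highest weights of the composition factors of $H^*(Y)$. Let $\lambda$ be maximal in it. Then $\Hom(\De(\lambda),Y[i])$ is the weight space $H^i(Y)_\lambda$, and $\Hom(Y,\Na(\lambda)[-i])$ is its dual. We obtain a map $Y\to\bigoplus_i H^i(Y)_\lambda\otimes\Na(\lambda)[-i]$ which is an isomorphism on $\lambda$-weight spaces. Its fibre receives no maps from shifts of $\De(\lambda)$, and the same maps as $Y$ from shifts of the other Weyl modules. Now induct on the size of the set.
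\end{proof}

\subsection{Small modules}
In types $E_8$, $F_4$ and $G_2$, the only \emph{small module} is by definition $\Na(\alpha_0)$, where $\alpha_0$ is the dominant short root. In the other types, the \emph{small modules} are the $\Na(\varpi)$ with $\varpi\neq0$ minuscule. For $c\in X/Q$, let $\VV_c$ consist of the finite direct sums of tensor products of small modules whose weights have class $c$.

\begin{lemma}\label{lemma embed}
Every finite-dimensional $G$-module $M$ embeds in a finite direct sum of tensor products of small modules.
\end{lemma}

\begin{proof}
Let $V$ be the sum of the small modules, and let $N$ be the kernel of $G\to SL(V)$. The weights of $V$ generate $X$, so $N\cap T=1$. The $T$-stable ideal $\Lie N$ contains no root vector $e_\alpha$, because $[e_\alpha,e_{-\alpha}]\neq0$ for simply connected $G$. Hence $N$ is \'etale, so central, and so trivial.

The quotient $SL(V)/G$ is affine \cite{Ri}. Therefore the evaluation map $\Ind_G^{SL(V)}M^*\to M^*$ is onto, and $M$ embeds in a finite-dimensional $SL(V)$-module $M'$.

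Let $\mathrm{St}$ be the $r$th Steinberg module of $SL(V)$, with $r\gg0$. By Kempf's theorem and the tensor identity, $M'\otimes\mathrm{St}$ and its dual have good filtrations. So $M'$ embeds in the tilting module $M'\otimes\mathrm{St}\otimes\mathrm{St}$. Each indecomposable tilting module of $SL(V)$ is a summand of a tensor product of exterior powers \cite[II.E]{Ja}, and $\Lambda^jV$ embeds in $V^{\otimes j}$.
\end{proof}

A class $\zeta\in H^n(G,Y\otimes E^{(1)})$ restricts to an element of $\HH^n(Y)\otimes E$, that is, to a linear map $E^*\to\HH^n(Y)$. We call the image the \emph{coefficient space} of $\zeta$.

\begin{lemma}\label{lemma lift}
Let $M\sub\HH^n(Y)$ be a $G$-submodule with weights of class $-c$. Then $M$ is the coefficient space of some $\zeta\in H^n(G,Y\otimes E^{(1)})$ with $E\in\VV_c$.
\end{lemma}

\begin{proof}
Embed $M^*$ in an injective $G$-module $J$. Tensor products with $J$ are injective, so the Lyndon--Hochschild--Serre spectral sequence gives
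\[
H^n(G,Y\otimes J^{(1)})=(\HH^n(Y)\otimes J)^G.
\]
The canonical element of $M\otimes M^*$ thus defines a class on the left. It comes from a finite-dimensional submodule $M'$ with $M^*\sub M'\sub J$. Embed $M'$ as in Lemma~\ref{lemma embed} and project to the part of class $c$.
\end{proof}

\section{OTI functors on costandard modules}\label{sec parity}

In this section we define the parity condition preserved by $-\otimes V^{(1)}$ and transfer it to $G_1$.

\subsection{Positive elements}
Let $W\ltimes pX$ act on $X$. If $g(y)=w(y+p\nu)$, we say that $g$ has \emph{class} $\nu+Q$ and \emph{sign} $(-1)^{\ell(w)}$. Class and sign are homomorphisms. For small $p$ a weight is usually fixed by elements of both signs, so we single out preferred elements. Put
\[
R_y=\{\beta\in R:\pr{y}{\beta}\in p\Z\},\qquad R_y^+=R_y\cap R^+.
\]

\begin{definition}
Let $\lambda,\mu$ be dominant. A \emph{positive element} $g:\mu\to\lambda$ is an element of $W\ltimes pX$ with $g(\mu+\rho)=\lambda+\rho$, whose linear part maps $R^+_{\mu+\rho}$ onto $R^+_{\lambda+\rho}$.
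\end{definition}

Composites and inverses of positive elements are positive.

\begin{lemma}\label{lemma unique}
There is at most one positive element $\mu\to\lambda$ of each class.
\end{lemma}

\begin{proof}
It suffices to consider a positive $g:\mu\to\mu$ of class $0$. It lies in the stabilizer of $y=\mu+\rho$ in the affine Weyl group $W\ltimes pQ$, and this stabilizer is generated by reflections. So the linear part of $g$ lies in the Weyl group of $R_y$. It preserves $R_y^+$ and is therefore trivial. Hence $g=1$.
\end{proof}

\begin{definition}
A pair $(\lambda,i)$ is \emph{$(\mu,c)$-admissible} if there is a positive element $\mu\to\lambda$ of class $c$ and sign $(-1)^i$. Let $\DD(\mu,c)$ consist of those $Y\in D^b(G)$ such that $\Hom(\De(\lambda),Y[i])=0$ unless $(\lambda,i)$ is $(\mu,c)$-admissible.
\end{definition}

By Lemma~\ref{lemma filtration}, $\DD(\mu,c)$ is the closure under extensions of the objects $\Na(\lambda)[-i]$ with $(\lambda,i)$ admissible.

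\subsection{Tensoring with a Frobenius twist}

\begin{thm}\label{thm pieri}
If $V$ is a small module of class $c$ and $\mu$ is dominant, then $\Na(\mu)\otimes V^{(1)}\in\DD(\mu,c)$.
\end{thm}

Put $y=\mu+\rho$. By the tensor identity, $\Na(\mu)\otimes V^{(1)}=I(\wt{y}\otimes V^{(1)})$. This is an iterated extension of the objects $I\wt{y+p\nu}$, where $\nu$ runs over the weights of $V$.

\begin{lemma}\label{lemma one weight}
Suppose that $\pr{y+p\nu}{\beta}>-p$ for all $\beta\in R^+$. Then either $I\wt{y+p\nu}=0$, or $I\wt{y+p\nu}\cong\Na(\lambda)[-\ell(w)]$ and $z\mapsto w(z+p\nu)$ is a positive element $\mu\to\lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma bott} we may assume that $w(y+p\nu)=\lambda+\rho$ with $\lambda$ dominant. For $\beta\in R_y^+$, the number $\pr{y+p\nu}{\beta}$ is a nonzero multiple of $p$ greater than $-p$. It is therefore positive, and so $w\beta\in R^+$.
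\end{proof}

If $V$ is minuscule then $\pr{\nu}{\beta}\geq-1$ for all weights $\nu$ and roots $\beta$, so the lemma proves Theorem~\ref{thm pieri}. The remaining three types are treated in Section~\ref{sec qm}.

Composing positive elements, we obtain by induction
\begin{equation}\label{eq iterate}
\Na(\mu)\otimes E^{(1)}\in\DD(\mu,c)\qquad\text{for all }E\in\VV_c.
\end{equation}

\subsection{Parity for the Frobenius kernel}

\begin{thm}\label{thm parity}
If the $G$-module $\HH^i(\De(\lambda)^*\otimes\Na(\mu))=\Ext^i_{G_1}(\De(\lambda),\Na(\mu))$ has a weight of class $-c$, then $(\lambda,i)$ is $(\mu,c)$-admissible.
\end{thm}

\begin{proof}
By Lemma~\ref{lemma lift}, $\Ext^i_G(\De(\lambda),\Na(\mu)\otimes E^{(1)})\neq0$ for some $E\in\VV_c$. Now apply \eqref{eq iterate}.
\end{proof}

\section{The cohomology ring}\label{sec ring}

We now show that parity forces every nonzero $G$-stable homogeneous ideal of $\HH$ to have zero annihilator, and that this leads to normality.

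\subsection{Cones of cohomology classes}
Let $\Omega$ be the group of positive elements $0\to0$. By Lemma~\ref{lemma unique} we may regard it as a subgroup of $X/Q$. Write $\varepsilon:\Omega\to\{\pm1\}$ for the sign. Call $Y\in D^b(G)$ \emph{$c$-even} if, whenever $\HH^i(Y)$ has a weight of class $d$, we have $c-d\in\Omega$ and $\varepsilon(c-d)=(-1)^i$.

\begin{lemma}\label{lemma even}
If $Y\in\DD(0,c)$ and $Y'\in\DD(0,0)$, then $Y\otimes Y'$ is $c$-even. In particular $Y$ is $c$-even.
\end{lemma}

\begin{proof}
The condition is closed under extensions. So we may take $Y=\Na(\lambda)[-a]$ and $Y'=\Na(\mu)[-b]$, with positive elements $g:0\to\lambda$ and $g':0\to\mu$ of classes $c,0$ and signs $(-1)^a,(-1)^b$. Let $\mu^*=-w_0\mu$. Conjugating $g'$ by $-w_0$ gives a positive $g'':0\to\mu^*$ of class $0$ and sign $(-1)^b$.

Suppose that $\HH^i(Y\otimes Y')=\Ext_{G_1}^{i-a-b}(\De(\mu^*),\Na(\lambda))$ has a weight of class $d$. Theorem~\ref{thm parity} gives a positive $k:\lambda\to\mu^*$ of class $-d$ and sign $(-1)^{i-a-b}$. Then $(g'')^{-1}kg\in\Omega$ has class $c-d$ and sign $(-1)^i$. For the last claim take $Y'=\Bbbk$.
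\end{proof}

\begin{prop}\label{prop cone}
Let $E\in\VV_{c'}$ and $0\neq\zeta\in H^n(G,E^{(1)})$. Let $C$ be the cone of $\zeta:\Bbbk\to E^{(1)}[n]$. Then $C\in\DD(0,0)$, and for every $c$ and every $Y\in\DD(0,c)$ the sequence
\[
0\to\HH(Y)\xrightarrow{\ \zeta\ }\HH(Y)\otimes E\to\HH(Y\otimes C)\to0
\]
is exact.
\end{prop}

\begin{proof}
We have $E^{(1)}\in\DD(0,c')$ by \eqref{eq iterate}. Since $\zeta\neq0$, it follows that $c'\in\Omega$ and $\varepsilon(c')=(-1)^n$. Composing with the inverse of this element of $\Omega$ shows that $E^{(1)}[n]\in\DD(0,0)$.

The space $\Hom(\De(\lambda),\Bbbk[i])$ vanishes unless $(\lambda,i)=(0,0)$, when it is a line. So $\zeta$ is injective on all these spaces, and $\Hom(\De(\lambda),C[i])$ is a quotient of $\Hom(\De(\lambda),E^{(1)}[n+i])$. Thus $C\in\DD(0,0)$.

By Lemma~\ref{lemma even}, both $Y$ and $Y\otimes C$ are $c$-even. The connecting map $\HH^i(Y\otimes C)\to\HH^{i+1}(Y)$ preserves weights, so it is zero.
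\end{proof}

\begin{prop}\label{prop ideal}
Let $\mathfrak a\sub\HH$ be a nonzero $G$-stable homogeneous ideal, and let $Y\in\DD(0,c)$. Then no nonzero element of $\HH(Y)$ is annihilated by $\mathfrak a$.
\end{prop}

\begin{proof}
Lemma~\ref{lemma lift} gives a nonzero $\zeta$ as in Proposition~\ref{prop cone} whose coefficient space lies in $\mathfrak a$. An element annihilated by $\mathfrak a$ is annihilated by $\zeta$.
\end{proof}

\subsection{Integrality and normality}

\begin{proof}[Proof of Theorem~\ref{thm A}(1)]
A nonzero nilpotent ideal annihilates its last nonzero power. So by Proposition~\ref{prop ideal}, $\HH$ has no nonzero nilpotent $G$-stable homogeneous ideal. If $p>2$, each odd-degree component generates such an ideal, so it vanishes. Hence $\HH$ is commutative for all $p$, and it is reduced. A minimal prime is homogeneous, and it is $G$-stable because $G$ is connected. It has a nonzero annihilator, so it is zero. Thus $\HH$ is a domain.

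Let $\mathfrak a$ be a nonzero $G$-stable homogeneous ideal. We claim that
\begin{equation}\label{eq hartogs}
\{f\in\operatorname{Frac}\HH: f\mathfrak a\sub\HH\}=\HH.
\end{equation}
Choose $\zeta\neq0$ with coefficient space in $\mathfrak a$, and let $C$ be its cone. By Proposition~\ref{prop cone}, $\HH(C)=(\HH\otimes E)/\HH\zeta$. If $f\mathfrak a\sub\HH$, then $f\zeta$ lies in $\HH\otimes E$, and its image in $\HH(C)$ is annihilated by $\mathfrak a$. Since $C\in\DD(0,0)$, this image is zero by Proposition~\ref{prop ideal}. So $f\zeta\in\HH\zeta$, and $f\in\HH$.

The conductor of the normalization of $\HH$ is a nonzero $G$-stable homogeneous ideal. Applying \eqref{eq hartogs} to it shows that $\HH$ is normal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm B}]
Part (1) follows from Theorem~\ref{thm parity} and Lemma~\ref{lemma unique}. For (2) we may assume that $\HH(\Na(\mu))\neq0$. Theorem~\ref{thm parity} then gives a positive element $\mu\to0$, so a shift of $\Na(\mu)$ lies in some $\DD(0,c)$. The torsion submodule of $\HH(\Na(\mu))$ is graded, $G$-stable and finitely generated. Its annihilator is therefore a nonzero $G$-stable homogeneous ideal, and Proposition~\ref{prop ideal} applies.
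\end{proof}

\subsection{The OTI functor at a nilpotent element}
Let $\zeta\in\HH^n$, with $n$ even if $p>2$, and represent it by a map from the $n$th syzygy of $\Bbbk$ to $\Bbbk$. Over $\Bbbk[x]/(x^p)$, the periodic resolution identifies this syzygy with $\Bbbk$ up to free summands. Hence $\Phi_x(\zeta)$ is an endomorphism of the unit object, that is, a scalar $\theta(\zeta)(x)$. Equivalently, $\zeta$ restricts to $\theta(\zeta)(x)$ times the standard generator of $H^n(\Bbbk[x]/(x^p),\Bbbk)$.

In the second form, $\theta$ is the map of Suslin, Friedlander and Bendel. By \cite[Theorem 1.14]{SFB1} and \cite[Theorem 5.2]{SFB2}, it is a natural ring homomorphism to $\Bbbk[\NN_p]$ with nilpotent kernel. Its composite with $S(\g^*)\to\HH$ is the Frobenius map, for a suitable normalization of $\g^*\to\HH^2$.

\begin{proof}[Proof of Theorem~\ref{thm A}(2) and (3)]
By part (1) and its proof, $\theta$ is defined on all of $\HH$ and is injective. We obtain finite surjective morphisms
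\[
\NN_p\to\Spec\HH\xrightarrow{\ \pi\ }\NN_p
\]
whose composite is the Frobenius morphism. So $\pi$ is bijective and purely inseparable, and it is $G$-equivariant.

Let $Z'$ be the stabilizer of the point above $x_0$. Then $Z_{\red}\sub Z'\sub Z$, and the reduced open subscheme $\pi^{-1}(\OO)$ is isomorphic to $G/Z'$. The ideal of its complement is nonzero, homogeneous and $G$-stable. Applying \eqref{eq hartogs} to the powers of this ideal gives $\Bbbk[G/Z']=\HH$.

Finally, let $K=\Bbbk(\OO)$. The group $G_1$ acts trivially on its own cohomology, so $K^p\sub\theta(\operatorname{Frac}\HH)\sub K^{\g}$. By Jacobson's Galois correspondence, $[K:K^{\g}]=p^{\dim[\g,x_0]}$. Hence $[K^{\g}:K^p]=p^{\dim\Lie Z-\dim Z}$, which bounds the degree as claimed.
\end{proof}

\begin{proof}[Proof of the Corollary]
Odd vanishing for $p>2$ was shown above. If $X/Q$ has odd order then $\varepsilon$ is trivial, and odd vanishing follows from Lemma~\ref{lemma even}.

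For (2), Lusztig (\cite{Lu1}, \cite{Lu2}) constructs a form of $u_\zeta$ over the discrete valuation ring $\Z[\zeta]_{(1-\zeta)}$. It is free of finite rank and reduces to the restricted enveloping algebra. Its bar complex consists of free modules of finite rank, and the reduction of this complex has no odd cohomology. By the universal coefficient theorem its cohomology is free, so the dimensions over the two fields agree.
\end{proof}

\subsection{Application: special linear and symplectic groups}

\begin{lemma}\label{lemma vector}
Let $V$ be a minuscule module with a weight $\nu$ such that $\rho+p\nu\in W\rho$. Then $Z'$ fixes a nonzero vector of $V$.
\end{lemma}

\begin{proof}
The pieces $I\wt{\rho+p\nu'}$ of $V^{(1)}$ have $G$-cohomology in a single parity, by Lemmas~\ref{lemma unique} and \ref{lemma one weight}. The piece for $\nu$ is a shift of $\Bbbk$. So there is a nonzero class in $H^*(G,V^{(1)})$, and by Proposition~\ref{prop cone} it restricts to a nonzero element of $(\HH\otimes V)^G=V^{Z'}$.
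\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm C}]
Centralizers are smooth in very good characteristic \cite[\S2]{Ja2}, so there are two cases.

Let $G=SL_n$ with $n=pm$. Then $x_0$ has Jordan type $(p^m)$, and its centralizer in $GL_n$ is $\widetilde Z=GL_m(\Bbbk[t]/(t^p))$. Let $\chi(g)=\det(g\bmod t)$. Then $Z=\ker\chi^p$ and $Z_{\red}=\ker\chi$. Adding $p$ to those entries of $\rho=(n-1,\dots,0)$ which are divisible by $p$ gives a permutation of $(n,\dots,1)$. So $Z'$ fixes a nonzero $v\in\Lambda^m\Bbbk^n$ by Lemma~\ref{lemma vector}. The group $\widetilde Z$ acts on the $Z_{\red}$-invariants of $\Lambda^m\Bbbk^n$ through $\widetilde Z/\ker\chi\cong\mathbb G_m$. Restricting to scalar matrices shows that it acts by $\chi$. Hence $Z'\sub\ker\chi$.

Let $G=Sp(V)$ with $\dim V=2n$, symplectic form $\omega$ and $p=2$. The orbit $\OO$ consists of the $x$ with $x^2=0$, of rank $n$, for which the symmetric form $\omega(xu,u')$ is not alternating. Indeed, these conditions are open in $\NN_2$ and define a single orbit. The subspace $L=\ker x_0$ is Lagrangian, and the form on $V/L$ has an orthonormal basis. Thus
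\[
Z=U_L\rtimes\{g\in GL_n:g^{t}g=1\},
\]
where $U_L$ is the unipotent radical of the stabilizer of $L$. Since $\rho-2\epsilon_n=(n,\dots,2,-1)\in W\rho$, the group $Z'$ fixes a nonzero $v\in V$. This vector is fixed by $U_L$ and by the permutation matrices, so it is a multiple of $(1,\dots,1)\in L$. The stabilizer of $v$ in $\{g^tg=1\}$ contains all $\Bbbk$-points of that group, so it has dimension at least $n(n-1)/2$. Its Lie algebra consists of the symmetric matrices annihilating $v$, and has dimension $n(n-1)/2$. The stabilizer of $v$ in $Z$ is therefore smooth, and $Z'=Z_{\red}$.
\end{proof}

\section{The quasi-minuscule module and the proof of Theorem \ref{thm pieri}}\label{sec qm}

Let $G$ have type $E_8$, $F_4$ or $G_2$, so that $X=Q$, and let $V=\Na(\alpha_0)$. The nonzero weights of $V$ are the short roots, each with multiplicity one. (In type $E_8$ all roots count as short.) For a short root $\nu$ we have $|\pr{\nu}{\beta}|\leq1$ unless $\beta=\pm\nu$.

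Fix a dominant $\mu$ and put $y=\mu+\rho$. Lemma~\ref{lemma one weight} applies to every weight of $V$ except the $-\gamma$ with $\gamma$ in
\[
\Gamma=\{\gamma\in R^+\text{ short}:\pr{y}{\gamma}\leq p\}.
\]
We will see that each $\gamma\in\Gamma$ contributes one class of the wrong parity, and that these classes cancel.

For a complex $N$ of $B$-modules, put
\[
h^i(N)=\Hom_B(\De(\mu),N[i])=\Hom_G(\De(\mu),IN[i]).
\]
We have $h(I_\alpha N)=h(N)$, naturally in $N$. Let $e$ span $h\wt{y}=h^0\wt{y}$.

\subsection{The exceptional weights}\label{sec exceptional}
Let $\gamma\in\Gamma$ have height $r+1$, and put $m=\pr{y}{\gamma}$. Set $\gamma_0=\gamma$ and $y_0=y$. For $1\leq i\leq r$ choose a simple root $\alpha_i$ with $\pr{\gamma_{i-1}}{\alpha_i}=1$, and set
\[
\gamma_i=s_{\alpha_i}\gamma_{i-1}=\gamma_{i-1}-\alpha_i,\qquad y_i=s_{\alpha_i}y_{i-1},\qquad m_i=\pr{y_{i-1}}{\alpha_i}.
\]
Then $\delta=\gamma_r$ is simple, and $\pr{y_i}{\gamma_i}=m$ for all $i$.

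We claim that $0<m_i<p$. The root $\alpha_i$ is not an inversion of $s_{\gamma_i}$, so $s_{\alpha_i}$ takes inversions of $s_{\gamma_i}$ to inversions of $s_{\gamma_{i-1}}$. By induction, $y_i$ is positive on the coroots of all inversions of $s_{\gamma_i}$. Both $\alpha_i^\vee$ and $\gamma_{i-1}^\vee-\alpha_i^\vee$ are coroots of inversions of $s_{\gamma_{i-1}}$. Hence $0<m_i<m\leq p$.

By \eqref{eq bott step} we now have
\begin{equation}\label{eq chain}
I_{\alpha_i}\wt{y_i}\cong I_{\alpha_i}\wt{y_{i-1}}[-1],\qquad
I_{\alpha_i}\wt{y_{i-1}-p\gamma_{i-1}}\cong I_{\alpha_i}\wt{y_i-p\gamma_i}[-1].
\end{equation}

\begin{lemma}\label{lemma exceptional}
\begin{enumerate}
\item If $\lambda\neq\mu$ and $\Hom(\De(\lambda),I\wt{y-p\gamma}[i])\neq0$, then $(\lambda,i)$ is $(\mu,0)$-admissible.
\item The odd part of $h\wt{y-p\gamma}$ is one-dimensional and lies in degree $2r+1$.
\item Any nonzero map $I_\delta\wt{y_r}\to I_\delta\wt{y_r-p\delta}[1]$ is nonzero on $h$.
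\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq chain}, $I\wt{y_r}\cong\Na(\mu)[-r]$ and $I\wt{y-p\gamma}\cong I\wt{y_r-p\delta}[-r]$. Let $L=I_\delta\wt{y_r}$, a simple module of dimension $m$. Let $z=s_\delta(y_r-p\delta)$, so that $\pr{z}{\delta}=2p-m$ and $I_\delta\wt{y_r-p\delta}[1]=\De_\delta\wt{z}$. If $m=p$ this module is $L$, and all three claims follow.

Suppose that $m<p$. The representation theory of $SL_2$ gives exact sequences
\[
0\to L\to\De_\delta\wt{z}\to L''\to0,\qquad 0\to L''\to\Na_\delta\wt{z}\to L\to0,
\]
with $L''$ simple and not isomorphic to $L$. The values of $y-p\gamma$ on positive coroots other than $\gamma^\vee$ exceed $-p$. Each of the $r+1$ reflections leading to $z$ deletes one negative value, and the last deletes the value on $\gamma^\vee$. So Lemma~\ref{lemma bott} applies to $z$. It shows that $I\wt{z}[-r-1]$ is zero or $\Na(\kappa)[-\ell(w)]$, where $w(y-p\gamma)=\kappa+\rho$. Since $\gamma\notin R_y$, the proof of Lemma~\ref{lemma one weight} shows that the corresponding element $\mu\to\kappa$ is positive. It is not the identity, so $\kappa\neq\mu$ by Lemma~\ref{lemma unique}.

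For $\lambda\neq\mu$ the module $L$ contributes nothing to $\Hom^*(\De(\lambda),-)$, and (1) follows. For $\lambda=\mu$ we have $h(\Na_\delta\wt{z})=0$, and $h(L)$ is $\Bbbk$ in degree $r$. So $h(L'')$ is $\Bbbk$ in degree $r+1$. The first sequence then shows that $h(L)\to h(\De_\delta\wt{z})$ is injective with cokernel $h(L'')$. This gives (2) and (3).
\end{proof}

\subsection{Explicit classes}
Fix a pinning of $G$. For each simple root $\alpha$, let $t_\alpha:U\to\mathbb G_a$ be the coordinate of the root $-\alpha$. Define classes
\[
a_\alpha\in H^1(B,-p\alpha),\qquad b_\alpha\in H^2(B,-p\alpha)
\]
by pulling back along $t_\alpha$ the cocycles $t^p$ and $\frac1p\partial(t^p)=\frac1p(t^p+t'^p-(t+t')^p)$ of $\mathbb G_a$. The class $b_\alpha$ restricts to a generator of $H^2$ of the Frobenius kernel of the root subgroup \cite[I.4.26]{Ja}. For $\beta=\sum n_\alpha\alpha$ with all $n_\alpha\geq0$, write $b^\beta=\prod b_\alpha^{n_\alpha}$.

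\begin{lemma}\label{lemma relation}
For $\gamma\in R^+$, the class $\eta_\gamma=a_\alpha b^{\gamma-\alpha}$ is the same for all simple roots $\alpha$ in the support of $\gamma$.
\end{lemma}

\begin{proof}
The support is connected, so it suffices to show that $a_\alpha b_{\alpha'}=b_\alpha a_{\alpha'}$ for adjacent $\alpha,\alpha'$. These classes are inflated from the quotient of $U$ with roots $-\alpha,-\alpha',-\alpha-\alpha'$, which is the Heisenberg group. We compute in its Hochschild complex over $\Z$, with coordinates $s,t,z$ such that $\partial z=-s\cup t$. Then $\partial(z^p)=-s^p\cup t^p+pw$ for an integral cochain $w$. Applying $\partial$ and dividing by $p$ gives
\[
\partial w=\tfrac1p\partial(s^p)\cup t^p-s^p\cup\tfrac1p\partial(t^p).\qedhere
\]
\end{proof}

\begin{prop}\label{prop nonzero}
For $\gamma\in\Gamma$, the class $\eta_\gamma e$ spans the odd part of $h\wt{y-p\gamma}$.
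\end{prop}

\begin{proof}
We keep the notation of Section~\ref{sec exceptional}. We show by descending induction on $i$ that $\eta_{\gamma_i}:h\wt{y_i}\to h\wt{y_i-p\gamma_i}$ is nonzero. By Lemma~\ref{lemma exceptional}(2), the case $i=0$ is the claim.

For $i=r$, the class $\eta_\delta=a_\delta$ defines a nonsplit extension of $\wt{y_r}$ by $\wt{y_r-p\delta}$. The evaluation map $I_\delta\wt{y_r}\to\wt{y_r}$ does not lift to this extension. Indeed a lift would be onto, whereas $I_\delta\wt{y_r}$ has dimension at most $p$ and so lacks the second weight. By adjunction, $I_\delta(a_\delta)\neq0$. Now apply Lemma~\ref{lemma exceptional}(3).

For the inductive step, put $\alpha=\alpha_i$, $\beta=\gamma_i$ and $k=m_i$, so that $\eta_{\gamma_{i-1}}=b_\alpha\eta_\beta$ and $0<k<p$. Consider the $P_\alpha$-modules
\[
M=I_\alpha\wt{y_{i-1}},\qquad M'=I_\alpha\wt{y_i-p\beta},\qquad N=\Ind_B^{P_\alpha}(-p\beta).
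\]
Over $SL_2$ they are $\Na(k-1)$, $\Na(p-k-1)$ and $\Na(p)$. By adjunction, $\eta_\beta$ is a map $\eta:\Bbbk\to N[d]$ over $P_\alpha$, followed by evaluation. Use the tensor identity and \eqref{eq chain} to apply $I_\alpha$ to the action of $b_\alpha\eta_\beta$ on $\wt{y_{i-1}}$ and to the action of $\eta_\beta$ on $\wt{y_i}$. Up to shift and sign, we obtain the two composites
\[
M\xrightarrow{1\otimes\eta}M\otimes N[d]\xrightarrow{\ \phi\ }M'[d+1],\qquad
M\xrightarrow{1\otimes\eta}M\otimes N[d]\xrightarrow{\ \psi\ }M'[d+1].
\]
Here $\phi$ is the multiplication $M\otimes N\to I_\alpha\wt{y_{i-1}-p\beta}$ followed by $I_\alpha(b_\alpha)$. The second composite is nonzero on $h$ by induction. So it suffices to show that $\phi$ spans $\Ext^1_{P_\alpha}(M\otimes N,M')$, for then $\psi$ is a multiple of $\phi$.

All weights of $M\otimes N$ and $M'$ lie in one coset of $\Z\alpha$, so this group embeds in the corresponding group for $SL_2$. The multiplication $\Na(k-1)\otimes\Na(p)\to\Na(p+k-1)$ is onto. Its kernel has the character of $\bigoplus_{0<j<k}\Na(p+k-1-2j)$ and so lies in other blocks. We are reduced to showing that $I_\alpha(b_\alpha)$ spans
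\[
\Ext^1_{SL_2}(\Na(p+k-1),\Na(p-k-1)).
\]
The tilting module of highest weight $p+k-1$ is an extension of the first module by the second, so this group has dimension at most one. By adjunction, $I_\alpha(b_\alpha)$ is the product of $b_\alpha$ with the evaluation map of $\Na(p+k-1)$. Over the Frobenius kernel of the root subgroup, $\Na(p+k-1)$ is a sum of Jordan blocks of sizes $p$ and $k$, and evaluation is the projection onto the top of the second block. Since $k<p$, this map is nonzero in the stable category, where $b_\alpha$ is invertible. Hence $I_\alpha(b_\alpha)\neq0$.
\end{proof}

\subsection{A surjectivity lemma}
Let $V_{j}$ be the sum of the weight spaces of $V$ of height $-j$. Let $f=\sum_\alpha f_\alpha$ be the sum of the negative simple root vectors of the pinning.

\begin{lemma}\label{lemma onto}
The map $f:V_j\to V_{j+1}$ is onto for $0\leq j<p$.
\end{lemma}

\begin{proof}
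A vector of $V_0$ killed by $f$ is $B$-invariant, hence $G$-invariant, hence zero. Both $\dim V_0$ and $\dim V_1$ equal the number of short simple roots, so the case $j=0$ follows. For $j\geq1$, the matrix entry of $f$ from $-\beta$ to $-\gamma$ is nonzero exactly when $\gamma-\beta$ is simple.

In type $G_2$ there is at most one short root of each positive height, and we are done. In type $F_4$ the same holds above height $4$. The short roots of heights $1$ to $4$ are
\[
0001,\,0010;\qquad 0011,\,0110;\qquad 1110,\,0111;\qquad 1111,\,0121.
\]
Each of $0001$, $0011$ and $1110$ lies below only one short root of the next height. So the three matrices are triangular and invertible.

In type $E_8$ we have $V=\g$. If $p\geq7$, the centralizer of $f$ in $\g$ has dimension $8$ \cite{Sp}, so $[f,\Lie B]=\Lie U$. Now let $p\leq5$. The nonzero matrix entries in a Chevalley basis are $\pm1$, and all the maps are onto over $\mathbb Q$. For $j=1$ the matrix is a signed incidence matrix of a tree, which is onto over $\Z$. For $j=2,3,4$ the matrices are of size $7\times7$.

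We write a root as its multiset of simple roots in Bourbaki's numbering. A linear form on $V_{j+1}$ annihilating the image of $f$ satisfies one equation for each root of height $j$. We eliminate variables to find the determinants.
\begin{itemize}
\item[$j=2$:] The equations for $13,78,67,56$ force vanishing at $134,678,567,456$. Those for $24,34,45$ each involve two of $234,245,345$. The determinant is nonzero, so it is $\pm2$.
\item[$j=3$:] The equations for $678,567$ force vanishing at $5678,4567$. Those for $134$, $234$, $245$, $456$ make the other five values equal up to sign. The equation for $345$ involves three of them. The determinant is $\pm1$ or $\pm3$.
\item[$j=4$:] The equations for $5678,1234,1345$ force vanishing at $45678,12345,13456$. Those for $2456,3456,4567$ each involve two of $23456,24567,34567$. The equation for $2345$ determines the value at $23445$. The determinant is $\pm2$.
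\end{itemize}
In each case the determinant is prime to $p$ when $j<p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm pieri}]
For $\lambda\neq\mu$, Lemmas~\ref{lemma one weight} and \ref{lemma exceptional}(1) show that $\Hom(\De(\lambda),\Na(\mu)\otimes V^{(1)}[i])$ vanishes unless $(\lambda,i)$ is admissible. It remains to prove that $h(\wt{y}\otimes V^{(1)})$ has no odd part.

Filter the $B$-module $V$ by height. The resulting spectral sequence has first page $\bigoplus_\nu V_\nu^{(1)}\otimes h\wt{y+p\nu}$, where $V_\nu$ is the weight space. By Lemmas~\ref{lemma unique} and \ref{lemma one weight}, only $\nu=0$ and $\nu\in-\Gamma$ contribute. By Proposition~\ref{prop nonzero}, the odd part of this page is
\[
\bigoplus_{\gamma\in\Gamma}V_{-\gamma}^{(1)}\otimes\eta_\gamma e.
\]
The extension between consecutive layers of $V^{(1)}$ has class $\sum_\alpha f_\alpha^{(1)}\otimes a_\alpha$. Let $\beta$ be zero or a positive short root, and let $v\in V_{-\beta}$. Lemma~\ref{lemma relation} gives
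\[
d_1(v^{(1)}\otimes b^\beta e)=\pm\sum_\alpha(f_\alpha v)^{(1)}\otimes\eta_{\beta+\alpha}e .
\]
Every $\gamma\in\Gamma$ is short, so $\htt\gamma\leq\pr{\rho}{\gamma}\leq\pr{y}{\gamma}\leq p$. By Lemma~\ref{lemma onto}, the whole odd part therefore lies in the image of $d_1$.
\end{proof}

\end{document}
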